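\documentclass{llncs}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{times}

\newcommand{\Ex}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}_2}
\newcommand{\eps}{\varepsilon}

\title{On deterministic approximate counting for non-deterministic automata}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that approximates, within a factor of $1\pm\eps$, the number of words of a given length accepted by a non-deterministic finite automaton ({\sc nfa}). On inputs of length $N$ it runs in time $2^{\mathrm{polylog}(N/\eps)}$. The algorithm extends to tree automata and to weighted alphabets. Its analysis rests on a recent communication lower bound for inner product due to Wunderlich.

By the same method we obtain a pseudorandom generator with polylogarithmic seed length for ordered non-deterministic read-once branching programs and for constant-depth circuits built on top of them.
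\end{abstract}

\section{Introduction}
\subsection{Results and motivation}
The problem \#{\sc nfa} asks how many words of length $n$ are accepted by a given non-deterministic finite automaton, with $n$ written in unary. Accepting \emph{runs} are easy to count, but one word may have exponentially many of them, and counting the \emph{words} is \#P-hard. The problem is complete for the class SpanL \cite{AJ}. It includes counting the models of a {\sc dnf} formula and computing the two-terminal reliability of an acyclic network \cite{ABM}.

Randomized approximation of \#{\sc nfa} is well understood. Kannan, Sweedyk and Mahaney \cite{KSM} gave a quasi-polynomial scheme in 1995, and Gore et al.\ \cite{Gore} extended it to context-free grammars. Arenas, Croquevielle, Jayaram and Riveros then found fully polynomial randomized schemes, first for word automata \cite{ACJR1} and later for tree automata \cite{ACJR2}. Such schemes now exist for grammars and for decomposable negation normal forms ({\sc dnnf}s) as well \cite{MdC}.

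Much less is known about deterministic approximation. For {\sc dnf} formulas, quasi-polynomial algorithms date from the early 1990s, see \cite{LV,GMR}. They exploit the fact that a term is a conjunction of literals, which has no counterpart for automata. For \#{\sc nfa} we know of no earlier deterministic algorithm with running time $2^{N^{o(1)}}$ on inputs of length $N$, even for estimating the fraction of accepted words with a small constant additive error.

Our main result (Theorem \ref{main}) is a deterministic algorithm with \emph{relative} error $\eps$ and running time $2^{O(\log^{25}(N/\eps))}$. It applies to arbitrary non-deterministic tree automata and allows weights on the letters. As a consequence, every function in SpanL has a deterministic quasi-polynomial approximation scheme. So does two-terminal reliability in directed acyclic graphs, for which randomized schemes were given in \cite{ABM,FG}. Through the reductions of \cite{ACJR2}, the same holds for counting the models of a structured {\sc dnnf} and the answers to a conjunctive query of bounded hypertree width.

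The method also gives a black-box result (Theorem \ref{prg}). We show that Nisan's generator \cite{Nisan}, designed for deterministic branching programs, fools ordered \emph{non-deterministic} read-once branching programs ({\sc nrobp}s) with a seed of polylogarithmic length. It even fools constant-depth circuits whose inputs are such programs. This class contains constant-depth circuits with a bottom layer of parity or threshold gates. For instance, we obtain seed length $\mathrm{polylog}(ns/\eps)$ for intersections of $s$ halfspaces over $\{0,1\}^n$, whereas the seed length of O'Donnell, Servedio and Tan \cite{OST} is polynomial in $1/\eps$.

Both results use recent progress in communication complexity. Cao, Qi and Wang \cite{CQW} and Kominers and Thaler \cite{KT} proved that inner product lies outside the communication polynomial hierarchy. Wunderlich \cite{Wun} strengthened this to hardness for randomized PP protocols. We use his result, quoted as Theorem \ref{wun}, as a black box. It appears in a preprint of December 2026 and builds on the preprint \cite{OpenAI}. Everything else needed for Theorems \ref{main} and \ref{prg} is proved here.

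We do not achieve polynomial time, and we have not tried to optimize the exponent $25$. Whether \#{\sc nfa} has a deterministic fully polynomial scheme remains open, as does the extension of our result to grammars and to unstructured {\sc dnnf}s.

\subsection{Outline of the proofs}
All that an automaton retains about a part of its input is the \emph{type} of that part: the set of states, or pairs of states, compatible with it. We represent a collection of parts by a weighted list of types. The only questions we ask about a list have the following form: given a set $S$, what is the total weight of the types that meet $S$?

The main theorem follows from two statements. Theorem \ref{shallow} says that the list of all trees of a given size can be assembled from short lists in $O(\log n)$ rounds of products and concatenations. This is a depth reduction in the style of \cite{VSBR}, a technique brought to approximate counting in \cite{Gore}. Theorem \ref{compress} says that, with only polylogarithmically many random bits, a list can be shortened so that the answers to \emph{all} the questions are approximately preserved. We shorten the lists after each round, as in the merge-and-reduce method \cite{CM}. The whole computation then uses so few random bits that we can try every choice and return the median.

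The difficulty lies in Theorem \ref{compress}. Short approximating lists are known to exist by independent sampling \cite{Sketch}. However, over a ground set of size $m$ there are $2^m$ questions, and a union bound over them is not available with so few random bits. We sample along the graph $\{(r,Mr)\}$ of a random matrix $M$ over $\FF$, and we replace the union bound by a communication argument. For each $M$, let $S(M)$ be the question on which the sample is worst. Give $M$ to one player and an entry of the list to the other. The event that the entry meets $S(M)$ is a union of $m$ rectangles, however complicated the map $M\mapsto S(M)$ is. If the sample were often bad, this union would distinguish $(r,Mr)$ from a uniform string, and would therefore give a slight advantage in predicting an inner product. We amplify the advantage and contradict Theorem \ref{wun}.

Section \ref{prelim} fixes the terminology. In Section \ref{scheme} we state the two auxiliary theorems and derive the main result from them. They are proved in Sections \ref{compressproof} and \ref{shallowproof}. Section \ref{generator} treats the generator. The Appendix contains a standard polynomial construction and the routine reductions behind the corollaries.

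\section{Preliminaries} \label{prelim}
Logarithms are to base $2$. Unless stated otherwise, random vectors and matrices over $\FF$ are uniform and independent. We write $\langle x,y\rangle$ for the inner product modulo $2$ and put $H(x,y)=(-1)^{\langle x,y\rangle}$.

A \emph{tree} over a finite alphabet $\Sigma$ is a rooted ordered tree in which every node has zero or two children and is labelled by a letter. Its \emph{size} $|t|$ is the number of its leaves. Given weights $\omega:\Sigma\to\mathbb{Q}_{\geq 0}$, the \emph{weight} of a tree is the product, over its nodes, of the weights of their labels.

\begin{definition}
A \emph{tree automaton} $\mathcal{A}$ consists of an alphabet $\Sigma$, a finite set $Q$ of states, a set $Q_f\subseteq Q$ of final states, and relations $\Delta_0\subseteq\Sigma\times Q$ and $\Delta_2\subseteq\Sigma\times Q^3$. A \emph{run} assigns a state to each node of a tree. At a leaf with label $\sigma$ and state $q$ we require $(\sigma,q)\in\Delta_0$. At a node with label $\sigma$ and state $q$ whose left and right children have states $q_1,q_2$ we require $(\sigma,q_1,q_2,q)\in\Delta_2$. A tree is \emph{accepted} if some run assigns a final state to its root.
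\end{definition}

We denote by $Z_n(\mathcal{A},\omega)$ the total weight of the accepted trees of size $n$. Each tree is counted once, regardless of the number of its runs.

A \emph{rectangle} on $X\times Y$ is a function $\alpha(x)\beta(y)$, where $\alpha:X\to\{0,1\}$ and $\beta:Y\to\{0,1\}$ are arbitrary. An \emph{$(s,d)$-circuit} has at most $s$ inputs, at most $s$ {\sc and} and {\sc or} gates of unbounded fan-in, and depth at most $d$. Negations are allowed and count towards neither size nor depth. An \emph{$(s,d)$-function} on $X\times Y$ is obtained by substituting rectangles for the inputs of an $(s,d)$-circuit. For example, a disjunction of $s$ rectangles is an $(s,1)$-function. The counting algorithm needs only this example; larger depth is used in Section \ref{generator}.

For a matrix $B$, let $\|B\|_{\max}$ be the largest absolute value of an entry. Ranks are taken over the reals.

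\begin{theorem}[Wunderlich \cite{Wun}, Theorem 1.2] \label{wun}
There is a constant $c>0$ such that the following holds for all sufficiently large $\ell$. Let $B$ be an integer matrix without zero entries, with rows and columns indexed by $\FF^\ell$. If $\Pr_{x,y}[H(x,y)B(x,y)<0]\leq 1/3$, then
\[
\log(2+\operatorname{rank}B)\cdot\log(2+\|B\|_{\max})\geq c\sqrt{\ell}.
\]
\end{theorem}

For a polynomial $p$, let $\|p\|$ be the sum of the absolute values of its coefficients. The next lemma is the construction of \cite{BRS,Tarui}. We prove it in Appendix \ref{apppoly} in order to verify the bound on $\|p\|$.

\begin{lemma} \label{probpoly}
Fix $d\geq 1$. Let $C$ be an $(s,d)$-circuit with $s\geq 2$, and let $0<\gamma\leq 1/2$. There is a random polynomial $p$ with integer coefficients such that $\Pr[p(z)\neq C(z)]\leq\gamma$ for each Boolean input $z$, and always $\|p\|\leq 2^{O(\log^{2d+1}(s/\gamma))}$.
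\end{lemma}

\section{The deterministic approximation scheme} \label{scheme}
We can now state our main result precisely.

\begin{theorem} \label{main}
There is a deterministic algorithm that, given a tree automaton $\mathcal{A}$, weights $\omega$, an integer $n\geq 1$ and a rational $0<\eps\leq 1/2$, returns a number $Z$ with
\[
(1-\eps)Z_n(\mathcal{A},\omega)\leq Z\leq(1+\eps)Z_n(\mathcal{A},\omega).
\]
It runs in time $2^{O(\log^{25}(N/\eps))}$, where $N$ is the length of the input with $n$ in unary and the weights in binary.
\end{theorem}

\begin{corollary} \label{apps}
Each of the following can be approximated deterministically within a factor of $1\pm\eps$ in time $2^{O(\log^{25}(N/\eps))}$.
\begin{enumerate}
\item The number of words of length $n$ accepted by an {\sc nfa}.
\item Any fixed function in SpanL.
\item The probability that one given vertex reaches another in a directed acyclic graph whose arcs are present independently with given rational probabilities.
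\end{enumerate}
\end{corollary}

The corollary is derived in Appendix \ref{appred}. The proof of the theorem is phrased in terms of the following objects.

\begin{definition}{\bf Lists.}\\
A \emph{list} $\Lambda$ over a finite set $U$ is a finite sequence of \emph{entries} $(X,w)$, where $X\subseteq U$ and $w\geq 0$ is a rational \emph{weight}. For $S\subseteq U$, let $\Lambda(S)$ be the total weight of the entries with $X\cap S\neq\emptyset$. A list $\Lambda'$ is \emph{$\rho$-close} to $\Lambda$ if $e^{-\rho}\Lambda(S)\leq\Lambda'(S)\leq e^{\rho}\Lambda(S)$ for every $S\subseteq U$.
\end{definition}

For a relation $R\subseteq U^4$ and sets $X_1,X_2,X_3\subseteq U$, put
\[
R(X_1,X_2,X_3)=\{u\mid (u_1,u_2,u_3,u)\in R\text{ for some }(u_1,u_2,u_3)\in X_1\times X_2\times X_3\}.
\]
The \emph{product} $R(\Lambda_1,\Lambda_2,\Lambda_3)$ of three lists has one entry $(R(X_1,X_2,X_3),w_1w_2w_3)$ for each choice of entries $(X_i,w_i)$ of $\Lambda_i$, $i=1,2,3$.

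\begin{lemma} \label{product}
If $\Lambda'_i$ is $\rho$-close to $\Lambda_i$ for $i=1,2,3$, then $R(\Lambda'_1,\Lambda'_2,\Lambda'_3)$ is $3\rho$-close to $R(\Lambda_1,\Lambda_2,\Lambda_3)$.
\end{lemma}

{\bf Proof.}
Fix $S$. For sets $X_2,X_3$, let $S(X_2,X_3)$ consist of all $u_1$ such that $R(\{u_1\},X_2,X_3)$ meets $S$. Then $R(X_1,X_2,X_3)$ meets $S$ exactly when $X_1$ meets $S(X_2,X_3)$. Hence
\[
R(\Lambda_1,\Lambda_2,\Lambda_3)(S)=\sum w_2w_3\,\Lambda_1(S(X_2,X_3)),
\]
where the sum is over the entries $(X_2,w_2)$ of $\Lambda_2$ and $(X_3,w_3)$ of $\Lambda_3$. Replacing the first argument by $\Lambda'_1$ therefore changes the value by a factor between $e^{-\rho}$ and $e^{\rho}$. The other two arguments are replaced in the same way. $\blacksquare$

A \emph{list program} over $U$ is a sequence of gates, one of which is the output. An \emph{input gate} holds an explicit list with integer weights. Every other gate is specified as a concatenation of products, each given by a relation and three earlier gates, not necessarily distinct. Thus each gate has a list as its \emph{value}, and this list may be exponentially long. Input gates have \emph{level} $0$. The level of any other gate is one more than the largest level of a gate it refers to.

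The following two theorems are proved in Sections \ref{compressproof} and \ref{shallowproof}, respectively.

\begin{theorem} \label{compress}
There are a constant $K$ and a deterministic procedure with the following properties. Let $|U|=m\geq 2$, let $0<\rho,\beta\leq 1/2$, and let $\ell\geq K\log^{12}(m/(\rho\beta))$ be an integer. Given a list $\Lambda$ over $U$ with at most $2^{4\ell}$ entries and a matrix $M\in\FF^{4\ell\times\ell}$, the procedure returns a list $\Lambda_M$ in time polynomial in $2^\ell$ and the length of its input.
\begin{enumerate}
\item $\Lambda_M$ has at most $m2^\ell$ entries, and its total weight is at most that of $\Lambda$. Each of its weights is $2^{-\ell}$ times a sum of weights of $\Lambda$.
\item For each fixed $\Lambda$, the list $\Lambda_M$ is $\rho$-close to $\Lambda$ with probability at least $1-\beta$ over $M$.
\end{enumerate}
\end{theorem}

\begin{theorem} \label{shallow}
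Given $\mathcal{A}$, integer weights $\omega$ and $n$ in unary, one can construct in polynomial time a list program over $Q\cup Q^2$ whose gates have level at most $2\lfloor\log n\rfloor+2$ and whose output value $\Lambda$ satisfies $\Lambda(Q_f)=Z_n(\mathcal{A},\omega)$.
\end{theorem}

{\bf Proof of Theorem \ref{main}.}
A tree of size $n$ has $2n-1$ nodes. Multiplying all the weights by a common denominator $D$ thus multiplies the answer by $D^{2n-1}$, so we may assume that the weights are integers. We may also assume that $Q\neq\emptyset$.

Construct the program of Theorem \ref{shallow}. Choose $P=N^{O(1)}$ that bounds $|U|$, the number of gates, the number of products in a gate, the lengths of the input lists and the bit lengths of their weights. Put
\[
h=2\lfloor\log n\rfloor+2,\qquad \rho=\eps 3^{-h},\qquad \beta=1/(3P).
\]
Since $3^h\leq 9n^4$, we can choose $\ell=O(\log^{12}(N/\eps))$ that satisfies the requirement of Theorem \ref{compress} and also $2^\ell\geq P^4$.

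Given matrices $M_1,\dots,M_h\in\FF^{4\ell\times\ell}$, we compute a \emph{stored list} for every gate, level by level. An input gate stores its value. At a gate of level $i\geq 1$ we form the prescribed concatenation of products of stored lists, apply the procedure of Theorem \ref{compress} with the matrix $M_i$, and store the result. By induction, each stored list has at most $P2^\ell$ entries. So the procedure receives at most $P(P2^\ell)^3\leq 2^{4\ell}$ entries, as required. The \emph{estimate} is $\Lambda'(Q_f)$, where $\Lambda'$ is the list stored at the output gate.

Let the matrices be random. A list given to the procedure at level $i$ depends only on $M_1,\dots,M_{i-1}$ and is therefore independent of $M_i$. By Theorem \ref{compress} and a union bound over the gates, with probability at least $2/3$ every call returns a list that is $\rho$-close to its input.

Assume that this event occurs. We claim that a list stored at level $i$ is $\rho_i$-close to the value of its gate, where $\rho_i=\rho(3^i-1)/2$. This is clear for $i=0$. For $i\geq 1$, each product is $3\rho_{i-1}$-close to the exact product by Lemma \ref{product}. Concatenation adds the quantities $\Lambda(S)$ and so preserves this bound. The procedure contributes a further $\rho$, and $3\rho_{i-1}+\rho=\rho_i$. This proves the claim. As $\rho_h\leq\eps/2$, the estimate is within a factor of $1\pm\eps$ of $Z_n(\mathcal{A},\omega)$.

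The deterministic algorithm computes the estimate for all $2^{4\ell^2h}$ choices of the matrices and returns a median. At least two thirds of the estimates lie in the required interval, so the median does too.

It remains to bound the sizes of the numbers. For any choice of the matrices, weights at levels up to $i$ are integer multiples of $2^{-b_i}$, where $b_0=0$ and $b_i=3b_{i-1}+\ell$. The total weight of a list at these levels is at most $V_i$, where $V_0=P2^P$ and $V_i=PV_{i-1}^3$. Hence all weights have $O(3^h(P+\ell))$ bits, and one estimate takes time $2^{O(\ell)}N^{O(1)}$. The total time is $2^{O(\ell^2h)}N^{O(1)}=2^{O(\log^{25}(N/\eps))}$. $\blacksquare$

\section{Proof of Theorem \ref{compress}} \label{compressproof}
Our goal is to shorten a list using a single small random matrix. The basis of the proof is the following statement: a player who holds $M$ and a player who holds a string cannot tell, by means of an $(s,d)$-function, whether the string lies on the graph of $M$.

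\begin{theorem} \label{engine}
For each $d\geq 1$ there is a constant $K_d$ such that the following holds. Let $s\geq 2$, $0<\delta\leq 1/2$, $\ell\geq K_d\log^{8d+4}(s/\delta)$ and $1\leq g\leq 4\ell$. Then every $(s,d)$-function $F$ on $\FF^{g\times\ell}\times\FF^{\ell+g}$ satisfies
\[
\bigl|\Ex_{M,r}\,F(M,(r,Mr))-\Ex_{M,z}\,F(M,z)\bigr|\leq\delta,
\]
where $M\in\FF^{g\times\ell}$, $r\in\FF^\ell$ and $z\in\FF^{\ell+g}$.
\end{theorem}

We postpone the proof to Subsection \ref{engineproof}. First we deduce that the graph of a random matrix is a good sample for all unions of given sets at once.

Let $|U|=m\geq 2$ and let $A_u\subseteq\FF^{5\ell}$, $u\in U$, be arbitrary sets. For $S\subseteq U$ and $M\in\FF^{4\ell\times\ell}$ put $A_S=\bigcup_{u\in S}A_u$ and
\[
\mathit{Err}(M,S)=\Pr_r[(r,Mr)\in A_S]-\Pr_z[z\in A_S].
\]

\begin{lemma} \label{sampler}
If $0<\delta\leq 1/2$ and $\ell\geq K_1\log^{12}(m/\delta)$, then
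\[
\Ex_M\max_{S\subseteq U}|\mathit{Err}(M,S)|\leq 2\delta.
\]
\end{lemma}

{\bf Proof.}
For each $M$, choose a set $S^+(M)$ maximizing $\mathit{Err}(M,S)$ and a set $S^-(M)$ minimizing it. Since $\mathit{Err}(M,\emptyset)=0$, we have
\begin{equation} \label{twosides}
\max_S|\mathit{Err}(M,S)|\leq \mathit{Err}(M,S^+(M))-\mathit{Err}(M,S^-(M)).
\end{equation}
Consider
\[
F(M,z)=\bigvee_{u\in U}\bigl([u\in S^+(M)]\wedge[z\in A_u]\bigr).
\]
This is an $(m,1)$-function, and it equals $1$ exactly when $z\in A_{S^+(M)}$. For this $F$, Theorem \ref{engine} says that $|\Ex_M \mathit{Err}(M,S^+(M))|\leq\delta$. The same argument applies to $S^-$. Taking expectations in (\ref{twosides}) completes the proof. $\blacksquare$

Lemma \ref{sampler} controls additive error, while $\Lambda(S)$ may be an exponentially small fraction of the total weight. We therefore divide the list into classes so that a class contributes to $\Lambda(S)$ only if its whole weight is at most $\Lambda(S)$.

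{\bf Proof of Theorem \ref{compress}.}
Delete the entries with an empty set or zero weight; this changes no $\Lambda(S)$. Assign each remaining entry $(X,w)$ to an element $v\in X$ with the smallest $\Lambda(\{v\})$, breaking ties by a fixed order. Let $\Lambda^v$ be the list of entries assigned to $v$, and let $W_v$ be its total weight.

Observe that
\begin{equation} \label{light}
\Lambda^v(S)>0\ \Longrightarrow\ W_v\leq\Lambda(S).
\end{equation}
Indeed, suppose that $(X,w)$ is assigned to $v$ and $u\in X\cap S$. The set of every entry of $\Lambda^v$ contains $v$. Together with the choice of $v$, this gives $W_v\leq\Lambda(\{v\})\leq\Lambda(\{u\})\leq\Lambda(S)$.

Consider a non-empty $\Lambda^v$ with entries $(X_1,w_1),\dots,(X_k,w_k)$. Identify $\FF^{5\ell}$ with $\{0,\dots,2^{5\ell}-1\}$ and define $\phi_v(z)=X_i$, where $i$ is the index with
\[
w_1+\dots+w_{i-1}\leq z2^{-5\ell}W_v<w_1+\dots+w_i.
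\]
The fraction of $z$ that select the index $i$ differs from $w_i/W_v$ by at most $2^{-5\ell}$. As $k\leq 2^{4\ell}$, for every $S$ we have
\begin{equation} \label{rounding}
\bigl|\Pr_z[\phi_v(z)\cap S\neq\emptyset]-\Lambda^v(S)/W_v\bigr|\leq 2^{-\ell}.
\end{equation}
Let $\Lambda^v_M$ have one entry $(\phi_v(r,Mr),\,2^{-\ell}W_v)$ for each $r\in\FF^\ell$. The procedure returns the concatenation $\Lambda_M$ of these lists. The time bound and the first property follow directly from this description.

For the second property put $\delta=\rho\beta/(8m^2)$. If $K$ is large enough, then $\ell\geq K_1\log^{12}(m/\delta)$ and $2^{-\ell}\leq\rho/(4m)$. Fix $v$ with $\Lambda^v$ non-empty and apply Lemma \ref{sampler} to the sets $A_u=\{z\mid u\in\phi_v(z)\}$, which do not depend on $M$. By Markov's inequality,
\[
\Pr_M\Bigl[\max_S|\mathit{Err}(M,S)|>\frac{\rho}{4m}\Bigr]\leq\frac{8m\delta}{\rho}=\frac{\beta}{m}.
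\]
Note that $\Lambda^v_M(S)=W_v\Pr_r[(r,Mr)\in A_S]$. By (\ref{rounding}) and a union bound over $v$, with probability at least $1-\beta$ we have
\begin{equation} \label{classerr}
|\Lambda^v_M(S)-\Lambda^v(S)|\leq\frac{\rho W_v}{2m}\qquad\text{for all such $v$ and all $S$.}
\end{equation}

Assume (\ref{classerr}) and fix $S$. If $\Lambda^v(S)=0$, then $\Lambda^v_M(S)=0$ as well, because $\Lambda^v_M$ uses only sets that occur in $\Lambda^v$. Otherwise (\ref{light}) bounds the error in (\ref{classerr}) by $\rho\Lambda(S)/(2m)$. Summing over $v$ gives $|\Lambda_M(S)-\Lambda(S)|\leq\rho\Lambda(S)/2$. Since $e^{-\rho}\leq 1-\rho/2$ and $1+\rho/2\leq e^\rho$, the list $\Lambda_M$ is $\rho$-close to $\Lambda$. $\blacksquare$

\subsection{Proof of Theorem \ref{engine}} \label{engineproof}
Theorem \ref{wun} excludes a constant advantage in computing $H$, whereas we must exclude a very small one. We bridge the gap by summing random translates, using the self-reduction of inner product employed in \cite{AW,Wun}. Such a sum reproduces only the \emph{sign} of $H$. This is why we need Theorem \ref{wun} rather than ordinary rigidity.

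\begin{lemma} \label{correlation}
For each $d\geq 1$ there is a constant $C_d$ such that the following holds. If $s\geq 2$, $0<\eta\leq 1/2$ and $\ell\geq C_d\log^{8d+4}(s/\eta)$, then every $(s,d)$-function $F$ on $\FF^\ell\times\FF^\ell$ satisfies $|\Ex_{x,y}F(x,y)H(x,y)|\leq\eta$.
\end{lemma}

{\bf Proof.}
Suppose that $\mu=\Ex_{x,y}F(x,y)H(x,y)$ satisfies $|\mu|>\eta$. For a matrix $G$ and $a,b\in\FF^\ell$ define
\[
G^{a,b}(x,y)=\operatorname{sgn}(\mu)\,(-1)^{\langle a,y\rangle+\langle x,b\rangle+\langle a,b\rangle}\,G(x+a,y+b).
\]
This operation permutes rows and columns and changes their signs, so it preserves rank and $\|\cdot\|_{\max}$. Moreover,
\[
H(x,y)F^{a,b}(x,y)=\operatorname{sgn}(\mu)\,H(x+a,y+b)F(x+a,y+b).
\]
For fixed $x,y$ and random $a,b$, this quantity has mean $|\mu|$ and variance at most $1$.

Take $k=\lceil 10/\eta^2\rceil$ independent pairs $(a_i,b_i)$. By Chebyshev's inequality, for each $x,y$,
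\begin{equation} \label{cheb}
\Pr\Bigl[H(x,y)\sum_{i=1}^kF^{a_i,b_i}(x,y)\leq 0\Bigr]\leq\frac{1}{k\eta^2}\leq\frac{1}{10}.
\end{equation}

Independently of these pairs, draw a polynomial $p$ for the circuit of $F$ by Lemma \ref{probpoly}, with $\gamma=1/(10k)$. Let $G$ be the integer matrix obtained by substituting the rectangles of $F$ into $p$. A product of rectangles is a rectangle, and $p$ has at most $\|p\|$ monomials. Hence both $\operatorname{rank}G$ and $\|G\|_{\max}$ are at most $\|p\|$. Put
\[
B(x,y)=1+2\sum_{i=1}^kG^{a_i,b_i}(x,y).
\]
The entries of $B$ are odd, so none of them is zero.

Fix $x,y$. With probability at least $9/10$, the matrices $G$ and $F$ agree at all $k$ points $(x+a_i,y+b_i)$. By (\ref{cheb}), with probability at least $4/5$ the sum in the definition of $B(x,y)$ is therefore a non-zero integer of sign $H(x,y)$. In that case $B(x,y)$ has this sign too. By averaging, we can fix the pairs and the polynomial so that $\Pr_{x,y}[H(x,y)B(x,y)<0]\leq 1/5$.

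Both $\operatorname{rank}B$ and $\|B\|_{\max}$ are at most
\[
1+2k\|p\|\leq 2^{O(\log^{2d+1}(s/\eta))}.
\]
If $C_d$ is large, then Theorem \ref{wun} applies to $\ell$ and yields $\sqrt{\ell}=O(\log^{4d+2}(s/\eta))$, with a constant depending only on $d$. For a sufficiently large $C_d$ this contradicts the assumption on $\ell$. $\blacksquare$

{\bf Proof of Theorem \ref{engine}.}
Put $\eta=\delta/(4\ell)$. Then $\log(s/\eta)\leq 2\max\{\log(s/\delta),\log(4\ell)\}$. For a large enough $K_d$, the assumption on $\ell$ thus implies $\ell\geq C_d\log^{8d+4}(s/\eta)$, and Lemma \ref{correlation} applies.

We use a hybrid argument. Let $a_1,\dots,a_g$ be the rows of $M$ and let $u_1,\dots,u_g$ be random bits. For $0\leq j\leq g$ put
\[
z_j=(r,\langle a_1,r\rangle,\dots,\langle a_j,r\rangle,u_{j+1},\dots,u_g).
\]
Then $z_0$ is uniform and independent of $M$, while $z_g=(r,Mr)$. As $g\eta\leq\delta$, it suffices to show that $|\Ex F(M,z_j)-\Ex F(M,z_{j-1})|\leq\eta$ for each $j\geq 1$.

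Fix $u_{j+1},\dots,u_g$ and all the rows except $a=a_j$. For $b\in\{0,1\}$ define
\[
F_b(a,r)=F\bigl(M,(r,\langle a_1,r\rangle,\dots,\langle a_{j-1},r\rangle,b,u_{j+1},\dots,u_g)\bigr).
\]
The first argument of $F$ now depends only on $a$, and the second only on $r$. So $F_0$ and $F_1$ are $(s,d)$-functions on $\FF^\ell\times\FF^\ell$. The average of $F(M,z_{j-1})$ over $u_j$ is $(F_0(a,r)+F_1(a,r))/2$, whereas
\[
F(M,z_j)=\frac{F_0(a,r)+F_1(a,r)}{2}+H(a,r)\,\frac{F_0(a,r)-F_1(a,r)}{2}.
\]
By Lemma \ref{correlation}, the expectation of the last term over $a,r$ has absolute value at most $\eta$. Averaging over the fixed rows and bits gives the required inequality. $\blacksquare$

\section{Proof of Theorem \ref{shallow}} \label{shallowproof}
We have to generate every tree of size $n$ exactly once, using only logarithmically many levels. Since trees can be deep, we also generate trees with a missing subtree.

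A \emph{context} is defined like a tree, except that exactly one leaf, the \emph{hole}, has no label. Its size is the number of labelled leaves, and its weight is the product over the labelled nodes. We write $c[o]$ for the result of putting a tree or context $o$ into the hole of $c$. We write $\sigma(o_1,o_2)$ for the object with root label $\sigma$, left part $o_1$ and right part $o_2$. Let ${\bf T}_k$ and ${\bf C}_k$ be the sets of all trees and all contexts of size $k$. In particular, ${\bf C}_0$ contains only the bare hole, which has weight $1$.

\begin{lemma} \label{split}
\begin{enumerate}
\item For $k\geq 2$, each tree in ${\bf T}_k$ has exactly one representation $c[\sigma(t_1,t_2)]$ with $\max\{|t_1|,|t_2|\}\leq k/2<|t_1|+|t_2|$.
\item For $k\geq 1$, each context in ${\bf C}_k$ has exactly one representation of the form $c[\sigma(c',t)]$ or $c[\sigma(t,c')]$ with $|c|\leq k/2<|c|+|t|$.
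\end{enumerate}
Here $c,c'$ are contexts, $t,t_1,t_2$ are trees and $\sigma\in\Sigma$.
\end{lemma}

{\bf Proof.}
For the first statement, consider the nodes whose subtrees have more than $k/2$ leaves. They form a path that starts at the root and, as $k\geq 2$, contains no leaf. The inequalities hold exactly when the displayed node labelled $\sigma$ is the last node of this path.

For the second statement, follow the path from the root to the hole. Each of its nodes other than the hole has one subtree hanging off the path. The sizes $k_1,k_2,\dots$ of these subtrees are positive and sum to $k$. The representation at the $i$-th node has $|c|=k_1+\dots+k_{i-1}$ and $|t|=k_i$. So the inequalities hold exactly for the least $i$ with $k_1+\dots+k_i>k/2$. $\blacksquare$

Let $U=Q\cup Q^2$. The \emph{type} $\tau(t)\subseteq Q$ of a tree is the set of states that its runs assign to the root. The type $\tau(c)\subseteq Q^2$ of a context is the set of pairs $(p,q)$ such that some run assigns $p$ to the hole and $q$ to the root, with no condition imposed at the hole.

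\begin{lemma} \label{types}
Fix $\sigma$, and let $\theta$ be one of the operations
\[
(c,t_1,t_2)\mapsto c[\sigma(t_1,t_2)],\quad
(c,c',t)\mapsto c[\sigma(c',t)],\quad
(c,c',t)\mapsto c[\sigma(t,c')].
\]
One can compute in polynomial time a relation $R_\theta\subseteq U^4$ such that
\[
\tau(\theta(o_1,o_2,o_3))=R_\theta(\tau(o_1),\tau(o_2),\tau(o_3))
\]
for all arguments $o_1,o_2,o_3$ of $\theta$.
\end{lemma}

{\bf Proof.}
A run on the composite object consists of runs on the three parts, joined by a transition at the node labelled $\sigma$. For the first operation we therefore take all tuples $((p,q),q_1,q_2,q)$ with $(\sigma,q_1,q_2,p)\in\Delta_2$. For the second we take all tuples $((p,q),(p',q_1),q_2,(p',q))$ with $(\sigma,q_1,q_2,p)\in\Delta_2$. For the third we take the tuples of this last form with $(\sigma,q_2,q_1,p)\in\Delta_2$. $\blacksquare$

{\bf Proof of Theorem \ref{shallow}.}
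For a set ${\bf O}$ of trees or contexts, let $\Lambda[{\bf O}]$ be the list with one entry for each $o\in{\bf O}$, consisting of the type and the weight of $o$. The order of the entries is immaterial. For a number $a$, let $a\Lambda[{\bf O}]$ be this list with all weights multiplied by $a$.

The program has a gate with value $a\Lambda[{\bf O}]$ for each
\[
{\bf O}\in\{{\bf T}_1,\dots,{\bf T}_n,{\bf C}_0,\dots,{\bf C}_n\}
\quad\text{and}\quad a\in\{1\}\cup\omega(\Sigma).
\]
The gates for ${\bf T}_1$ and ${\bf C}_0$ are input gates, with $|\Sigma|$ entries and one entry, respectively.

Let ${\bf O}$ be any other of these sets. The conditions in Lemma \ref{split} involve only the sizes of the three parts. Thus ${\bf O}$ is a disjoint union of sets $\theta({\bf O}_1\times{\bf O}_2\times{\bf O}_3)$, one for each choice of a letter $\sigma$, a corresponding operation $\theta$ and an admissible triple of sizes. Moreover, $\theta$ is injective on each of these products. There are $O(|\Sigma|n^2)$ choices. The weight of a composite object is $\omega(\sigma)$ times the product of the weights of its parts. By Lemma \ref{types}, $a\Lambda[{\bf O}]$ is the concatenation of the products
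\[
R_\theta\bigl(a\Lambda[{\bf O}_1],\ \omega(\sigma)\Lambda[{\bf O}_2],\ \Lambda[{\bf O}_3]\bigr).
\]
All three arguments are values of gates, and we take this concatenation as the specification of the gate.

To bound the levels, put $\lambda({\bf C}_0)=0$ and, for $k\geq 1$,
\[
\lambda({\bf T}_k)=2\lfloor\log k\rfloor+1,\qquad \lambda({\bf C}_k)=2\lfloor\log k\rfloor+2.
\]
In Lemma \ref{split} every part has size at most $k/2$, except possibly the tree $t$ in the second statement. Parts of size at most $k/2$ come from sets with $\lambda\leq 2\lfloor\log k\rfloor$. The exceptional tree has size at most $k$, so it comes from a set with $\lambda\leq 2\lfloor\log k\rfloor+1<\lambda({\bf C}_k)$. Hence each gate refers only to gates with smaller $\lambda$. It follows that the program is well defined and that its levels are at most $2\lfloor\log n\rfloor+2$.

The construction takes polynomial time. The output gate is the one with value $\Lambda[{\bf T}_n]$. A tree is accepted exactly when its type meets $Q_f$, so $\Lambda[{\bf T}_n](Q_f)=Z_n(\mathcal{A},\omega)$. $\blacksquare$

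\section{A pseudorandom generator for ordered {\sc nrobp}s} \label{generator}
An \emph{ordered {\sc nrobp}} of width $w$ on variables $x_1,\dots,x_n$ has layers $V_0,\dots,V_n$ of at most $w$ nodes each, a root in $V_0$ and a leaf in $V_n$. Every edge goes from some $V_{i-1}$ to $V_i$ and is labelled by $x_i$ or $\neg x_i$. A node may have any number of outgoing edges. The program accepts an assignment if all the literals on some root-leaf path are true.

A map $G$ into $\{0,1\}^n$ \emph{$\eps$-fools} a Boolean function $f$ if $|\Ex_y f(G(y))-\Ex_x f(x)|\leq\eps$, where the seed $y$ and the string $x$ are uniform.

\begin{theorem} \label{prg}
Fix $d\geq 0$. For all $n,s,w\geq 2$ and $0<\eps\leq 1/2$ there is a generator with seed length $O(\log^{16d+25}(nsw/\eps))$ that $\eps$-fools every $(s,d)$-circuit whose inputs are ordered {\sc nrobp}s of width $w$ on $x_1,\dots,x_n$. Each output bit is computable in time polynomial, and space linear, in the seed length. In particular, a single program is fooled with seed length $O(\log^{25}(nw/\eps))$.
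\end{theorem}

{\bf Proof.}
Put $h=\lceil\log n\rceil$, $\delta=\eps/(2n)$ and $\ell=\lceil K_{d+1}\log^{8d+12}(2sw/\delta)\rceil$. We use the generator of \cite{Nisan} with linear hash functions. The seed consists of $r\in\FF^\ell$ and $M_1,\dots,M_h\in\FF^{\ell\times\ell}$. Define
\[
G_0(r)=r,\qquad G_i(r)=G_{i-1}(r)\,G_{i-1}(M_ir),
\]
where juxtaposition denotes concatenation. The output is the first $n$ bits of $G_h(r)$. The seed has $\ell+h\ell^2$ bits. Each block of the output is obtained by applying at most $h$ of the matrices to $r$, which gives the bounds on time and space.

Let $f$ be computed by a circuit as in the statement. By adding dummy layers to the programs, we regard $f$ as a function of $\ell 2^h$ variables. Let $D_i$ be the distribution of $G_i(r_1)\cdots G_i(r_{2^{h-i}})$, where the $r_j$ are independent and the random matrices are shared by all blocks. Then $D_0$ is uniform and $D_h$ is the distribution of $G_h(r)$.

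A sample from $D_{i-1}$ consists of $2^{h-i}$ segments $G_{i-1}(r_j)G_{i-1}(r'_j)$ with independent $r_j,r'_j$. We turn it into a sample from $D_i$ by replacing $r'_j$ with $M_ir_j$, one segment at a time, from left to right. Over all $i$ there are $2^h-1<2n$ replacements. It suffices to show that each of them changes the expectation of $f$ by at most $\delta$.

Consider the replacement in segment $j$. Fix $M_1,\dots,M_{i-1}$ and the random vectors of all the other segments. The part of the string before segment $j$ is now a function of $M_i$ alone. The rest is a function of the pair $z=(r_j,r'_j)$ alone.

A program accepts exactly when some node $v$ of the layer between these two parts is reachable from the root under the first part and reaches the leaf under the second part. For each $v$ this condition is a rectangle in $(M_i,z)$. Hence $f$ is a $(2sw,d+1)$-function of $(M_i,z)$. Before the replacement $z$ is uniform and independent of $M_i$, and after it $z=(r_j,M_ir_j)$. By Theorem \ref{engine} with $g=\ell$, the expectation changes by at most $\delta$. Averaging over the fixed values completes the proof. $\blacksquare$

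We record two consequences, both derived in Appendix \ref{appred}. For the second, consider a non-deterministic logspace machine with one-way access to a random string of polynomial length. The machine accepts for a given random string if it has an accepting computation on it. Let $\mathrm{BP}\cdot\mathrm{NL}$ be the class of languages decided in this way with error probability at most $1/3$.

\begin{corollary} \label{prgapps}
\begin{enumerate}
\item Constant-depth circuits of size $s$ on $n$ variables, with an additional bottom layer of at most $s$ symmetric or linear threshold gates, are $\eps$-fooled by an explicit generator with seed length $\mathrm{polylog}(ns/\eps)$. The threshold gates may have arbitrary real weights.
\item $\mathrm{BP}\cdot\mathrm{NL}\subseteq\mathrm{DSPACE}(\log^{25}n)$.
\end{enumerate}
\end{corollary}

\appendix
\section{Proof of Lemma \ref{probpoly}} \label{apppoly}
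By De Morgan's laws we may assume that all gates are {\sc or} gates. After removing repeated wires, each gate has at most $4s$ arguments $z_i$.

Consider one gate. For each $j\in\{0,\dots,\lceil\log 4s\rceil\}$, choose $\lceil 6\ln(s/\gamma)\rceil$ independent random sets of arguments, including each argument independently with probability $2^{-j}$. Let $I_1,\dots,I_D$ be all the chosen sets, so that $D=O(\log^2(s/\gamma))$. Represent the gate by
\[
1-\prod_{k=1}^D\Bigl(1-\sum_{i\in I_k}z_i\Bigr).
\]
If all arguments are $0$, this polynomial is $0$. Suppose that $a\geq 1$ arguments are $1$, and let $j=\lceil\log a\rceil$. A set chosen for this $j$ contains exactly one of them with probability $a2^{-j}(1-2^{-j})^{a-1}\geq 1/(2e)>1/6$; for $a=1$ the probability is $1$. If this happens for some set, the polynomial equals $1$. So on each Boolean input the error probability is at most $\gamma/s$.

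Compose these polynomials along the circuit, representing negation by $1-z$, and call the result $p$. Fix an input of the circuit. With probability at least $1-\gamma$, the polynomial of every gate is correct on the true values of the arguments of that gate. In this case $p$ is correct, by induction along the circuit.

The norm $\|\cdot\|$ is subadditive and submultiplicative. Define $B_0=2$ and $B_i=(6sB_{i-1})^D$. Since $1+(1+4sB_{i-1})^D\leq B_i$, induction shows that $B_i$ bounds the norms of the polynomials of all nodes of depth at most $i$ and of their negations. A second induction gives $\log B_i\leq(2D)^i\log(6s)$. Hence $\log B_d=O(\log^{2d+1}(s/\gamma))$. $\blacksquare$

\section{Reductions for Corollaries \ref{apps} and \ref{prgapps}} \label{appred}
{\bf Proof of Corollary \ref{apps}.}
Given an {\sc nfa}, add two letters $\triangleright,\diamond$ of weight $1$ and a non-final state $\bot$. Encode a word $a_1\cdots a_n$ by the tree $t_n$, where $t_0$ is a leaf labelled $\triangleright$ and $t_i=a_i(t_{i-1},\diamond)$. Let $\Delta_0$ consist of $(\diamond,\bot)$ and the pairs $(\triangleright,q)$ with $q$ initial. Let $\Delta_2$ contain $(a,p,\bot,q)$ for each transition from $p$ to $q$ on the letter $a$. The accepted trees of size $n+1$ are exactly the encodings of the accepted words of length $n$. Theorem \ref{main} now gives the first statement, and also its version with weights on the letters.

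A function in SpanL counts the distinct outputs of the accepting computations of a non-deterministic logspace transducer running in polynomial time. On a given input, the configuration graph becomes an {\sc nfa} for these outputs once the transitions without output are eliminated. Summing the estimates over the polynomially many output lengths proves the second statement.

For the third statement we follow \cite{ABM}. Number the arcs $e_1,\dots,e_n$ according to a topological order of their tails, so that the numbers increase along every directed path. Take an {\sc nfa} with states $(i,v)$, where $0\leq i\leq n$ and $v$ is a vertex, and with letters $(i,0),(i,1)$ for $1\leq i\leq n$. Both letters with index $i$ lead from $(i-1,v)$ to $(i,v)$. If $e_i=(u,v)$, the letter $(i,1)$ also leads from $(i-1,u)$ to $(i,v)$. The initial state is the source with index $0$, and the final state is the target with index $n$. The accepted words describe exactly the arc sets that contain a path from the source to the target. If $e_i$ is present with probability $p_i$, give $(i,1)$ the weight $p_i$ and $(i,0)$ the weight $1-p_i$. The total weight of the accepted words is then the required probability. $\blacksquare$

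{\bf Proof of Corollary \ref{prgapps}.}
A symmetric function of a set of literals is computed by an ordered program of width $O(n)$ that counts the true literals.

For threshold gates we use the reduction to equations from \cite{HP}. A non-constant threshold function can be written as $\sum_i w_iy_i\geq t$, where $y_i$ is a literal of $x_i$, and $w_i\geq 0$ and $t\geq 1$ are integers smaller than $2^J$ with $J=O(n\log n)$ \cite{Muroga}. For $0\leq j\leq J$ put
\[
v_j=\sum_i\lfloor w_i/2^j\rfloor y_i-\lceil t/2^j\rceil.
\]
Then $v_J=-1$ and $2v_{j+1}\leq v_j\leq 2v_{j+1}+n+1$. If some $v_j$ is non-negative, then so is $v_0$. Conversely, if $v_0\geq 0$, then the largest $j$ with $v_j\geq 0$ satisfies $v_j\leq n-1$. The function is therefore the disjunction of the equations $v_j=a$, over $0\leq j<J$ and $0\leq a<n$.

We have $|v_j-a|<2^b$ for some $b=O(n\log n)$. So an equation holds exactly when it holds modulo each of the first $b$ primes. Each such congruence is checked by an ordered program whose width is the prime. Thus a threshold gate is a depth-two circuit of polynomial size over ordered programs of polynomial width. The first statement follows from Theorem \ref{prg}.

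For the second statement, we may assume that the machine reads its entire random string before accepting and has a unique accepting configuration. On a fixed input of length $n$, acceptance as a function of the random string is computed by an ordered {\sc nrobp} of polynomial length and width, whose nodes are configurations. Enumerate the seeds of the generator of Theorem \ref{prg} with $\eps=1/10$. For each seed, decide acceptance by Savitch's algorithm, recomputing the bits of the generator when they are needed. The majority answer is correct, and the space used is $O(\log^{25}n)$. $\blacksquare$

\end{document}
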